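# Correlation asymptotics for the infinite-horizon Lorentz flow and Dettmann's conjecture in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the leading asymptotics of correlations for the billiard flow of a planar periodic Lorentz gas with infinite horizon, for all Hölder observables. For observables of mean zero, trajectories that collide before time $t$ contribute $O(t^{-3/2})$, and this exponent is optimal. This proves Dettmann's correlation conjecture in the plane, and with it the long-predicted $c/t$ law for the velocity autocorrelation. For the velocity we obtain an infinite asymptotic expansion in the powers $t^{-1},t^{-3/2},t^{-7/4},t^{-15/8},\dots$, with explicit coefficients.

## 1. Introduction

### 1.1 Setting

Remove from a flat two-torus finitely many convex scatterers with disjoint closures and $C^3$ boundaries of positive curvature. Let $Q$ be the remaining table and $|Q|$ its area. The billiard flow $\Phi^t$ acts on $M=Q\times S^1$, with points $(q,p)$, and preserves normalised Lebesgue measure $\mu$. Put
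$$\rho_{v,w}(t)=\int v\;w\circ\Phi^t\,d\mu-\int v\,d\mu\int w\,d\mu .$$
We write $C^\eta(M)$ for the usual Hölder space. No matching condition is imposed at collisions, so the components of the velocity $p$ are allowed. Let $n_t$ be the number of collisions during $(0,t]$, and let $M_t=\{n_t=0\}$.

A *corridor* $H$ is a maximal open strip in the plane that misses the lifted scatterers, together with one of its two unit directions $e_H$. Modulo the lattice there are finitely many corridors. We assume there is at least one (*infinite horizon*).

Let $\Delta_H$ be the width of $H$, and let $P_H$ be the length of a primitive lattice vector parallel to it. In coordinates $(x,z)\in(\mathbb R/P_H\mathbb Z)\times(0,\Delta_H)$ with $e_H=(1,0)$, define
$$v_H(x)=\int_0^{\Delta_H}v(x,z,e_H)\,dz .$$

The two sides of $H$, labelled by $\varsigma\in\mathbb Z/2\mathbb Z$, touch scatterers at points that we call *contacts*. Let $I_\varsigma$ be the finite set of contacts on side $\varsigma$, modulo the period. For $i\in I_\varsigma$, let $K_i$ be the curvature at $i$, and let $L_i$ be the distance from the preceding contact on the same side. Thus $\sum_{i\in I_\varsigma}L_i=P_H$.

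### 1.2 Previous results

For slowly mixing billiard *maps*, Bruin, Melbourne and Terhesiu [BMT] obtained asymptotic formulas for correlations, using the operator renewal theory of Sarig [Sa] and Gouëzel [Go]. These formulas concern observables with nonzero mean supported away from the slow part of phase space. See [BK] for later improvements and [MT] for semiflows.

The Lorentz *flow* mixes exponentially when the horizon is finite [BDL]. For infinite horizon, a $c/t$ law for the velocity autocorrelation has been predicted since the 1980s [FM, Bl]. Dettmann [De, Conjecture 3] formulated the expected mechanism, in any dimension: for Hölder $v,w$ of mean zero,
$$\int_{M\setminus M_t}v\;w\circ\Phi^t\,d\mu=o(\mu(M_t)).$$
In the plane, $\mu(M_t)$ is of order $1/t$.

The central limit theorem with normalisation $\sqrt{t\log t}$ is known [SV, CD], but it does not determine the correlations. The best result on correlations is due to Bálint, Butterley and Melbourne [BBM]. They prove $\rho_{v,w}(t)=O(1/t)$ when one observable has sufficiently many derivatives in the flow direction, and they show that this rate cannot be improved in general. Their hypothesis excludes the velocity, and they pose the bound $O(1/t)$ for Hölder observables as an open problem [BBM, Remark 1.1(b)]. To my knowledge, no asymptotic formula for $\rho_{v,w}$ has been proved for this flow.

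### 1.3 New results

**Theorem 1.** *Let $\eta\in(0,1]$, and let $v,w\in C^\eta(M)$ have mean zero and norm at most $1$. Then, uniformly in $v,w$ and $t\ge1$,*
$$\int_{M\setminus M_t}v\;w\circ\Phi^t\,d\mu=O(t^{-3/2}),\tag{1.1}$$
$$\rho_{v,w}(t)=\frac1{2\pi|Q|\,t}\sum_H\int_0^{P_H}v_H(x)\,w_H(x+t)\,dx+O\big(t^{-1-\min\{\eta,1/2\}}\big).\tag{1.2}$$
*The exponent in (1.1) is optimal for every table.*

This proves Dettmann's conjecture in the plane for disjoint scatterers, and it solves the problem in [BBM]. Higher dimensions are not treated here.

The coefficient of $1/t$ in (1.2) is quasiperiodic, so $t\rho_{v,w}(t)$ need not converge. For observables of arbitrary mean that vanish on the collision-free orbits, subtracting the means gives
$$t\rho_{v,w}(t)\to\sum_H\frac{P_H\Delta_H^2}{2\pi|Q|}\int v\,d\mu\int w\,d\mu .$$
This special case is the continuous-time counterpart of [BMT].

For the next result put $\delta_k=2^{-k}$. For each corridor define
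$$G_\varsigma(s)=\frac1{(1-s)P_H}\sum_{i\in I_\varsigma}L_i\,(8K_iL_i)^{-s},\qquad c_{0,H}=\frac{P_H\Delta_H^2}{2\pi|Q|},$$
$$c_{k,H}=\frac{P_H\,\Delta_H^{3-\delta_k}}{\pi|Q|\,(2-\delta_k)}\sum_{\varsigma\in\mathbb Z/2\mathbb Z}\ \prod_{l=1}^kG_{\varsigma+l}(\delta_l)\qquad(k\ge1).$$
All $c_{k,H}$ are positive. Let $\mathbf C_k=\sum_Hc_{k,H}\,e_H\otimes e_H$.

**Theorem 2.** *For every $n\ge1$,*
$$\int p\otimes(p\circ\Phi^t)\,d\mu=\sum_{k=0}^{n-1}\mathbf C_k\,t^{-2+2^{-k}}+O\big(t^{-2+2^{-n}}\big).$$

For example, take discs of radius $r\in(1/\sqrt8,1/2)$ centred on $\mathbb Z^2$, and put $\Delta=1-2r$. Then
$$\int p\cdot(p\circ\Phi^t)\,d\mu=\frac{2\Delta^2}{\pi(1-\pi r^2)}\left(\frac1t+\frac{4\sqrt{2r\Delta}}{3\,t^{3/2}}\right)+O(t^{-7/4}).$$

Integrating Theorem 2 twice gives the mean square displacement in the plane.

**Corollary.** *There is a constant matrix $\mathbf B$ such that*
$$\int(q_t-q_0)^{\otimes2}\,d\mu=2\mathbf C_0\,t\log t+\mathbf B\,t-8\mathbf C_1\sqrt t+O(t^{1/4}).$$

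The leading term is predicted in [Bl, De], and [De] reports an announced proof of it by Bálint, Chernov and Dolgopyat.

**Method.** Section 2 proves a renewal theorem for hyperbolic flows that requires no differentiability along the flow. Its hypothesis is Cramér's condition for the *distribution* of the temporal distance function. Section 3 verifies this condition for the Lorentz flow, which reduces the problem to trajectories with at most $\log^3t$ collisions. Sections 4 and 5 evaluate their contribution.

Throughout, $t$ is large and $N=\lceil\log^3t\rceil$. Positive constants $C,c$ may change from line to line. So may the arbitrarily small number $\epsilon>0$, which absorbs powers of $\log t$.

## 2. A renewal theorem for flows

### 2.1 Statement

Let $\mathcal A$ be countable, and let $F$ be the shift on $\Sigma=\mathcal A^{\mathbb Z}$. Write $\mathbf x=(x_j)=(\omega,x)$, where $\omega$ consists of the coordinates $j<0$ and $x$ of the coordinates $j\ge0$. Let $m$ be an invariant probability measure with corresponding marginals $m_-$ and $m_+$. Write $\mathbf x\sim_n\mathbf x'$ if $x_j=x_j'$ for $|j|\le n$.

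Fix $\theta\in(0,1)$. Give the one-sided shift the metric $\theta^{\min\{j:\,x_j\ne x_j'\}}$, and let $\mathcal B$ be the space of bounded Lipschitz functions, with norm $|u|_\infty+|u|_\theta$.

We assume that $m_+$ is full-branch Gibbs–Markov. That is, its transfer operator satisfies
$$\mathcal L^nu(x)=\sum_{\mathbf a\in\mathcal A^n}g_{\mathbf a}(x)\,u(\mathbf ax),$$
where the functions $\log g_a$, $a\in\mathcal A$, are uniformly Lipschitz. The following consequences are standard [AD]:
$$\|g_{\mathbf a}\|_{\mathcal B}\le Cm[\mathbf a],\qquad c_0\,m_-\times m_+\le m\le C\,m_-\times m_+,\qquad \Big\|\mathcal L^nu-\int u\,dm_+\Big\|_{\mathcal B}\le Ce^{-cn}\|u\|_{\mathcal B}.\tag{2.1}$$

Let $R$ be an integrable roof function with $\inf R>0$ and
$$|R(\mathbf x)-R(\mathbf x')|\le C\theta^n\qquad(\mathbf x\sim_n\mathbf x',\ n\ge0).\tag{2.2}$$
The suspension flow $F_t$ on $\{(\mathbf x,u):0\le u<R(\mathbf x)\}$ preserves $\tilde\mu=m\times du/\bar R$, where $\bar R=\int R\,dm$. Let $\tilde n_t$ be the number of returns to the base during $(0,t]$.

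Regard an observable $v$ as a family of functions $v_{\mathbf x}(u)$, extended by zero outside $[0,R(\mathbf x))$. Call $v$ *regular* if $|v|\le1$ and, for fixed $C,\eta>0$,
$$\|v_{\mathbf x}-v_{\mathbf x'}\|_{L^1(\mathbb R)}\le CR(\mathbf x)\theta^n\ \ (\mathbf x\sim_n\mathbf x'),\qquad \|v_{\mathbf x}(\cdot+s)-v_{\mathbf x}\|_{L^1(\mathbb R)}\le CR(\mathbf x)|s|^\eta.\tag{2.3}$$
Jumps along the flow are allowed.

For a function $f$ on $\Sigma$, put $\square f=f(\omega,x)-f(\omega,x')-f(\omega',x)+f(\omega',x')$. The *temporal distance* is
$$D(\omega,\omega',x,x')=\sum_{j\in\mathbb Z}\square(R\circ F^j).$$
The series converges by (2.2). Let $\mathbb E$ denote expectation for independent $\omega,\omega'\sim m_-$ and $x,x'\sim m_+$. Our hypothesis is
$$\sup_{|b|\ge b_0}\big|\mathbb E\,e^{ibD}\big|<1\quad\text{for every }b_0>0.\tag{C}$$

**Theorem 3.** *Assume (C), and let $R\in L^\beta(m)$ with $\beta>1$. Then, uniformly over regular $v,w$ of mean zero,*
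$$\int_{\{\tilde n_t\ge1\}}v\;w\circ F_t\,d\tilde\mu=O\big(t^{-\min\{\beta,\,2\beta-2\}+\epsilon}\big).$$
*Moreover, $\tilde\mu(1\le\tilde n_t\le n)\le Cn^{\beta+2}t^{-\beta}$ for all $n\ge1$.*

### 2.2 A spectral gap of order $1/\log|b|$

We use Sinai's reduction to a one-sided roof. Fix a past $\omega^*$ and set
$$\chi(\omega,x)=\sum_{j\ge0}\big(R\circ F^j(\omega,x)-R\circ F^j(\omega^*,x)\big),\qquad h=R-\chi+\chi\circ F .$$
Then $\chi$ is bounded and $h$ depends only on $x$. Splitting the series at $j=n/2$ shows that $\chi$ and $h$ satisfy (2.2) with $\sqrt\theta$ in place of $\theta$. We increase $\theta$ whenever necessary; (2.1) remains valid.

Put $h_n=\sum_{j<n}h\circ F^j$ and $\mathcal L_bu=\mathcal L(e^{-ibh}u)$. With $b_*=2+|b|$, the branch formula gives
$$|\mathcal L_b^nu|_\infty\le|u|_\infty,\qquad|\mathcal L_b^nu|_\theta\le C_*b_*|u|_\infty+\theta^n|u|_\theta.\tag{2.4}$$
Following Dolgopyat [Do], define $\|u\|_b=\max\{|u|_\infty,\ |u|_\theta/(2C_*b_*)\}$. Then $\|\mathcal L_b^n\|_b\le3/2$ for all $n$.

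**Proposition 4.** *Assume (C). For every $b_0>0$ there are $C,c>0$ such that*
$$\|\mathcal L_b^j\|_b\le Ce^{-cj/\log b_*}\qquad(|b|\ge b_0,\ j\ge0).$$

*Proof.* Let $\|u\|_b\le1$ and $n=\lceil A\log b_*\rceil$, where $A$ is a large constant. Choose $f$ with $|f|=1$ and $f\,\mathcal L_b^nu=|\mathcal L_b^nu|$. Let $\omega^n$ denote the last $n$ symbols of $\omega$. Then
$$\int|\mathcal L_b^nu|\,dm_+=\int f(x)\,u(\omega^nx)\,E(\omega,x)\,dm,\qquad E(\omega,x)=e^{-ibh_n(\omega^nx)}.$$
Replace $u(\omega^nx)$ by $u_0(\omega)=u(\omega^nx^*)$, where $x^*$ is fixed. The error is $O(b_*\theta^n)$. Since $m-c_0\,m_-\times m_+$ is a positive measure of mass $1-c_0$,
$$\int|\mathcal L_b^nu|\,dm_+\le1-c_0+c_0|I|+Cb_*\theta^n,\qquad I=\iint f(x)u_0(\omega)E(\omega,x)\,dm_-\,dm_+ .$$

Two applications of Cauchy–Schwarz (the usual box-norm inequality) remove $f$ and $u_0$:
$$|I|^4\le\iint\Big|\int E(\omega,x)\overline{E(\omega',x)}\,dm_+(x)\Big|^2dm_-(\omega)\,dm_-(\omega')=\mathbb E\,e^{-ibD_n},$$
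where $D_n=\sum_{j=-n}^{-1}\square(h\circ F^j)$.

Replacing $R$ by $h$ does not change $D$, because $\square(\chi\circ F^j)\to0$ as $|j|\to\infty$. Also $\square(h\circ F^j)=0$ for $j\ge0$. Hence $|D-D_n|\le C\theta^n$, and
$$|I|^4\le|\mathbb E\,e^{ibD}|+Cb_*\theta^n.$$
By (C), there is $c_1\in(0,1/4)$ such that $\int|\mathcal L_b^nu|\,dm_+\le1-2c_1$ for all large $A$, uniformly in $|b|\ge b_0$.

The function $|\mathcal L_b^nu|$ has $\mathcal B$-norm $O(b_*)$. So (2.1) gives, for large $A$,
$$|\mathcal L_b^{2n}u|\le\mathcal L^n|\mathcal L_b^nu|\le1-2c_1+Cb_*e^{-cn}\le1-c_1.$$
By (2.4), $|\mathcal L_b^{2n}u|_\theta/(2C_*b_*)\le\frac12+\theta^{2n}\le\frac34$. Thus $\|\mathcal L_b^{2n}\|_b\le1-c_1$, and the result follows by iteration. ∎

### 2.3 Proof of Theorem 3

By decreasing $\beta$ slightly, we may assume that it is not an integer. As in [Po], decompose according to the number of returns:
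$$J_n(t)=\bar R\int_{\{\tilde n_t=n\}}v\;w\circ F_t\,d\tilde\mu=\iint v_{\mathbf x}(u)\,w_{F^n\mathbf x}(u+t-R_n(\mathbf x))\,du\,dm,$$
where $R_n=\sum_{j<n}R\circ F^j=h_n+\chi-\chi\circ F^n$. Put
$$V_{\mathbf x}(s)=v_{\mathbf x}(\chi(\mathbf x)+h(\mathbf x)-s),\qquad W_{\mathbf x}(s)=w_{\mathbf x}(\chi(\mathbf x)+s).$$
For $n\ge1$, a change of variables gives
$$J_n(t)=\int(V_{\mathbf x}*W_{F^n\mathbf x})\big(t-h_{n-1}(F\mathbf x)\big)\,dm.\tag{2.5}$$

The families $V,W$ are bounded by $1$, have total integral zero, and satisfy (2.3) with a larger $\theta$. Their supports lie in $[-C,R(\mathbf x)+C]$.

Set $\ell(a)=\sup_{[a]}R+C'$ and $\ell_j=\ell(x_j)$. We take $C'$ large enough that $\ell_0-1$ bounds both $|h(\mathbf x)|$ and the absolute value of every point in these supports. Note that $\ell_0\in L^\beta$.

**Step 1: few returns.** The integrand in (2.5) is bounded by $2\min(\ell_0,\ell_n)$. It vanishes unless $\ell_0+\dots+\ell_n\ge t$, and then $\ell_j\ge t/(n+1)$ for some $j$. For each $j$, choose $i(j)\in\{0,n\}$ different from $j$. By (2.1),
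$$|J_n(t)|\le2\sum_{j=0}^n\int\ell_{i(j)}1_{\{\ell_j\ge t/(n+1)\}}\,dm\le Cn^{\beta+1}t^{-\beta}.$$
Mean zero was not used here, so taking $v=w=1$ proves the last assertion of the theorem. We also obtain $\sum_{n=1}^{3N}|J_n(t)|=O(t^{-\beta+\epsilon})$.

**Step 2: smoothing.** Let $\zeta$ be a smooth probability density supported in $[-1,1]$, and let $\delta=t^{-(\beta+1)/\eta}$. Take the conditional expectation of $V_{\mathbf x}$ given the word $\mathbf a=(x_{-N},\dots,x_N)$, and convolve it with $\delta^{-1}\zeta(\cdot/\delta)$. Call the result $V'_{\mathbf a}$. Define $W'_{\mathbf a}$ in the same way.

These families are bounded by $1$, have total integral zero, and are supported in $[-C,\ell_0]$. Define $J_n'$ from them by (2.5). By (2.3),
$$|J_n-J_n'|\le C(\theta^N+\delta^\eta).$$
Since $h_n\ge n\inf R-C$, both $J_n(t)$ and $J_n'(t)$ vanish for $n>Ct$. The total replacement error is therefore $O(t^{-\beta})$. It remains to estimate $\sum_{n>3N}J_n'(t)$.

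Keep $N$ and $\delta$ fixed, and write $\hat f(b)=\int e^{-ibs}f(s)\,ds$. Split the Birkhoff sum in (2.5) into its first $N$ terms, its last $N$ terms, and the rest. For $n=2N+1+j$ this gives
$$\widehat{J_n'}(b)=\int\mathcal W(b)\,\mathcal L_b^j\mathcal V(b)\,dm_+,\tag{2.6}$$
where
$$\mathcal V(b)(x)=\sum_{\mathbf a=(a_{-N},\dots,a_N)}g_{\mathbf a}(x)\,e^{-ibh_N(a_1\dots a_Nx)}\,\widehat{V'_{\mathbf a}}(b),\qquad \mathcal W(b)(x)=e^{-ibh_N(x)}\,\widehat{W'}_{x_0\dots x_{2N}}(b).$$
By (2.1), $\|\mathcal V(b)\|_b\le C|\hat\zeta(\delta b)|$ and $\|\mathcal W(b)\|_{L^1(m_+)}\le C$. In particular, Fourier inversion applies to (2.6). We must sum over $j\ge N$.

Fix a smooth cutoff $0\le\psi\le1$ with sufficiently small support, equal to $1$ near $0$. Split the inversion integral using $1=\psi^6+(1-\psi^6)$.

**Step 3: high frequencies.** By Proposition 4, the part with $1-\psi^6$ contributes at most
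$$C\int|\hat\zeta(\delta b)|\,(\log b_*)\,e^{-cN/\log b_*}\,db .$$
For $|b|\le\delta^{-2}$, the exponential is at most $e^{-c\log^2t}$. For $|b|>\delta^{-2}$, we have $|\hat\zeta(\delta b)|\le C_A|b|^{-A}$ for every $A$. So this contribution decays faster than any power of $t$.

**Step 4: low frequencies.** For $|b|\le1$, the $l$-th derivative in $b$ of the branch $a$ of $\mathcal L_b$ has norm $O(m[a]\ell(a)^l)$. By interpolation, this branch has $C^\beta$ norm $O(m[a]\ell(a)^\beta)$. Summing over $a$ shows that $b\mapsto\mathcal L_b$ is $C^\beta$.

On the support of $\psi$, perturbation theory gives
$$\mathcal L_b^j=\lambda(b)^j\,\Pi(b)+O(e^{-cj}).$$
Here the eigenvalue $\lambda$ and the rank-one projection $\Pi$ are $C^\beta$, with $\lambda(0)=1$ and $\lambda'(0)=-i\bar R$. Proposition 4 shows that $|\lambda(b)|<1$ for $b\ne0$. The remainder contributes $O(e^{-cN})$.

Let $u_b$ be the eigenfunction with integral $1$. Define functions $A_1,A_2$ on $\mathbb R$ by
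$$\hat A_1=\psi^2\int\Pi\,\mathcal V\,dm_+,\qquad\hat A_2=\psi^2\int\mathcal W\,u_b\,dm_+ .$$
The mean-zero assumptions give $\int A_1=\int A_2=0$. We claim that
$$|A_1(s)|+|A_2(s)|\le CN^\beta(1+|s|)^{-\beta}.\tag{2.7}$$

To prove this, let $\check\psi$ be the inverse transform of $\psi$, and let $S_{\mathbf a}=\sum_{j=-N}^N\ell(a_j)$. The inverse transform of $\psi\mathcal V$ is
$$\sum_{\mathbf a}g_{\mathbf a}(x)\,(V'_{\mathbf a}*\check\psi)\big(s-h_N(a_1\dots a_Nx)\big).$$
The shift $h_N$ is bounded by $S_{\mathbf a}$ and has Lipschitz constant $O(1)$ in $x$. Since $\check\psi$ is a Schwartz function, $V'_{\mathbf a}*\check\psi$ and its derivative are $O(S_{\mathbf a}^\beta(1+|s|)^{-\beta})$ at the shifted argument. The $\mathcal B$-norm of the sum is therefore at most
$$C\sum_{\mathbf a}m[\mathbf a]S_{\mathbf a}^\beta\,(1+|s|)^{-\beta}\le CN^\beta(1+|s|)^{-\beta}.$$
The same argument bounds the inverse transform of $\psi\mathcal W$ in $L^1(m_+)$. The remaining factors $\psi\Pi$ and $\psi u_b$ are $C^\beta$ with compact support, so their inverse transforms are $O((1+|s|)^{-\beta})$. This decay is preserved under convolution, because $\beta>1$. This proves (2.7).

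By (2.7), $\hat A_1$ is Hölder. It vanishes at $0$, so $\hat A_1\hat A_2/b$ is integrable. We may therefore sum the geometric series by dominated convergence. What remains is the inverse transform, at $t$, of
$$\big[\psi\lambda^N\big]\cdot\Big[\frac{ib\,\psi}{1-\lambda}\Big]\cdot\Big[\frac{\hat A_1\hat A_2}{ib}\Big].\tag{2.8}$$
We estimate the inverse transform of each factor.

*First factor.* Its $C^\beta$ norm is $O(N^{\beta+1})$, so its inverse transform is $O(N^{\beta+1}(1+|s|)^{-\beta})$.

*Second factor.* Let $f=1-\lambda$, and let $f_0$ be its Taylor polynomial at $0$ of degree $\lfloor\beta\rfloor$. The function $b\psi/f_0$ is smooth, so it suffices to treat $b\psi(f_0-f)/(ff_0)$.

Put $b=\varrho y$, with $0<\varrho\le1$ and $\frac12\le|y|\le2$. As functions of $y$, both $f/\varrho$ and $f_0/\varrho$ are bounded in $C^\beta$ and bounded away from zero on the support of the cutoff. The difference $f-f_0$ has $C^\beta$ norm $O(\varrho^\beta)$. Hence $b\psi(f_0-f)/(ff_0)$ has $C^\beta$ norm $O(\varrho^{\beta-1})$ in $y$. A dyadic partition of unity now bounds its inverse transform by
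$$C\sum_{\varrho=1,\frac12,\frac14,\dots}\varrho^\beta(1+\varrho|s|)^{-\beta}\le C(1+|s|)^{-\beta}\log(2+|s|).$$

*Third factor.* Its inverse transform $Z$ vanishes at infinity and satisfies $Z'=A_1*A_2$. Since $A_1$ and $A_2$ have integral zero,
$$Z(s)=-\iint A_1(u)A_2(u')\big(1_{\{u+u'>s\}}-1_{\{u>s\}}-1_{\{u'>s\}}\big)\,du\,du'.$$
Let $s\ge1$. If $|u'|\le s/2$, the bracket vanishes unless $|u-s|\le|u'|$. This region contributes at most
$$CN^{2\beta}s^{-\beta}\int_0^s(1+u')^{1-\beta}\,du'.$$
The region $|u|\le s/2$ is symmetric. The remaining region contributes $O(N^{2\beta}s^{2-2\beta})$. Negative $s$ is treated by reflection. Hence
$$|Z(s)|\le CN^{2\beta}(1+|s|)^{-\min\{\beta,\,2\beta-2\}}.$$

Convolving the three bounds shows that the inverse transform of (2.8) at $t$ is $O(t^{-\min\{\beta,2\beta-2\}+\epsilon})$. ∎

## 3. Application to the Lorentz flow

Let $X$ be the collision space, with the usual coordinates $(r,\phi)$. Let $T$ be the collision map and $\tau$ the free flight time, so that $\inf\tau>0$. We use the unnormalised invariant measure $d\nu=\cos\phi\,dr\,d\phi$, for which
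$$d\mu=\frac{d\nu\,du}{2\pi|Q|},\qquad0\le u<\tau.$$

We recall the standard geometry of long flights [Bl; CM, §4.10].

**(H)** A free segment of large length $t$ stays within $O(1/t)$ of some corridor $H$ and makes an angle $O(1/t)$ with $e_H$. Moreover, $\nu(\tau>t)=O(t^{-2})$.

We also use Young's structure [Yo], established for infinite horizon by Chernov [Ch1]. See also [BBM, §9].

**(Y1)** There are a curvilinear rectangle in $X$ and two families of curves crossing it: pairwise disjoint local stable manifolds, and pairwise disjoint local unstable manifolds. Each stable leaf meets each unstable leaf exactly once. Let $Y$ be the set of intersection points. For $n\ge0$, $T^n$ is smooth along stable leaves and contracts them by $C\theta^n$. The same holds for $T^{-n}$ along unstable leaves.

**(Y2)** Up to a null set, $Y$ is partitioned into sets $Y_a$, each a union of stable leaves of $Y$. There are return times $\sigma(a)$ such that $T^{\sigma(a)}$ maps $Y_a$ onto a union of unstable leaves of $Y$, respecting both families of leaves. The map $T^\sigma$ preserves a probability $\mu_Y$, and its quotient along stable leaves is full-branch Gibbs–Markov.

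**(Y3)** We have $\mu_Y(\sigma>n)=O(e^{-cn})$, and $\sum_{j\ge0}T^j_*(\mu_Y|_{\{\sigma>j\}})$ is a constant multiple of $\nu$. In particular, $\mu_Y\le C\nu$.

Coding the natural extension of $T^\sigma$ by itineraries gives $(\Sigma,F,m)$ as in Section 2. On an invariant set of full measure, the factor map is
$$\pi(\omega,x)=\gamma^u(\omega)\cap\gamma^s(x),$$
where the past determines the unstable leaf and the future determines the stable leaf. Put $R=\sum_{j<\sigma}\tau\circ T^j\circ\pi$. Then $(\mathbf x,u)\mapsto\Phi^u\pi\mathbf x$ is a measure-preserving semiconjugacy from the suspension to the billiard flow.

The one-form $\varpi=p\cdot dq$ on $X$ satisfies $|d\varpi|=d\nu$. By the first variation of length, wherever $T$ is smooth,
$$d\tau=T^*\varpi-\varpi.\tag{3.1}$$

**Lemma 5.** *The roof $R$ satisfies (2.2) and lies in $L^\beta$ for every $\beta<2$. If $\|v\|_{C^\eta}\le1$, then the lift $v_{\mathbf x}(u)=v(\Phi^u\pi\mathbf x)$ is regular.*

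*Proof.* For $\beta\ge1$ we have $R^\beta\le\sigma^{\beta-1}\sum_{j<\sigma}\tau^\beta\circ T^j\circ\pi$. Its integral is a constant times the integral of $\sigma^{\beta-1}\tau^\beta$ over the discrete tower in (Y3). On that tower $\sigma$ has all moments, and $\tau$ has all moments of order below $2$. Hölder's inequality gives $R\in L^\beta$ for $\beta<2$.

Let $\mathbf x\sim_n\mathbf x'$. Join $\pi\mathbf x$ to $\pi\mathbf x'$ by an unstable arc followed by a stable arc. The first is the preimage of an arc of a leaf under $n+1$ returns. The second is the image of an arc of a leaf under $n$ returns. By (Y1), their images under $T^j$ have length $O(\theta^n)$ for $0\le j\le\sigma$.

Corresponding collision points and velocities of the two trajectories therefore differ by $O(\theta^n)$. By (3.1), which telescopes, so do corresponding collision times. In particular, (2.2) holds.

The two trajectories are thus $O(\theta^n)$-close in $Q\times S^1$, except during a set of times of length $O(\sigma\theta^n)$. Since $\sigma\le CR$, this gives the first bound in (2.3), with $\theta^\eta$ in place of $\theta$. The second bound holds because $v_{\mathbf x}$ is $\eta$-Hölder between at most $\sigma+1$ jumps.

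Finally, these estimates allow us to extend $R$ and $\mathbf x\mapsto v_{\mathbf x}\in L^1(\mathbb R)$ by continuity to all of $\Sigma$. ∎

The next proof starts from the classical identification of temporal distance with area, which also underlies the finite-horizon results [Ch2, BDL].

**Lemma 6.** *The distribution of $D$ is absolutely continuous. Hence (C) holds.*

*Proof.* The leaves $\gamma^u(\omega),\gamma^u(\omega'),\gamma^s(x),\gamma^s(x')$ bound a quadrilateral. By (3.1) and (Y1), the terms $j\ge0$ in the definition of $D$ telescope to the integrals of $\varpi$ along its two stable sides. The terms $j<0$ telescope to the integrals along its two unstable sides. Together they give the integral around the loop through the corners
$$(\omega,x),\quad(\omega',x),\quad(\omega',x'),\quad(\omega,x').$$
By Stokes' theorem, $|D|$ is the $\nu$-measure of the quadrilateral.

Each family of leaves is linearly ordered. Individual leaves have measure zero, because $\mu_Y\le C\nu$. Let $U(x)$ be the $m_+$-measure of the stable leaves preceding $\gamma^s(x)$. Then $U$ is uniformly distributed on $[0,1]$. Likewise, for almost every $(\omega,\omega')$, the unstable leaves between $\gamma^u(\omega)$ and $\gamma^u(\omega')$ have $m_-$-measure $\varkappa>0$.

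Fix such $\omega,\omega'$, and fix $x$. A quadrilateral contains all intersections of intermediate leaves. Using $\nu\ge c\,\pi_*m$ and (2.1), we obtain, for $x',x''$ in a set of full measure,
$$|D(\omega,\omega',x,x'')-D(\omega,\omega',x,x')|=|D(\omega,\omega',x',x'')|\ge c\varkappa\,|U(x')-U(x'')|.$$
Hence $m_+\{x':D\in J\}\le|J|/(c\varkappa)$ for every interval $J$. Almost every conditional law of $D$ is therefore absolutely continuous, and so is the law of $D$.

Its characteristic function is continuous, has modulus less than $1$ away from $0$, and tends to $0$ at infinity. This gives (C). ∎

**Proposition 7.** *For $v,w$ as in Theorem 1,*
$$\rho_{v,w}(t)=\int_{\{n_t\le N\}}v\;w\circ\Phi^t\,d\mu+O(t^{-2+\epsilon}).$$

*Proof.* Apply Theorem 3 with $\beta$ close to $2$. This gives the statement with $\{\tilde n_t=0\}$ in place of the lift of $\{n_t\le N\}$. The symmetric difference of these two sets lies in
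$$\{\sigma>N\}\cup\{1\le\tilde n_t\le N\}.$$
The first set has $\tilde\mu$-measure $O(e^{-cN})$, by (Y3) and Hölder's inequality. The second has measure $O(t^{-2+\epsilon})$, by Theorem 3. ∎

## 4. The flights that follow a long flight

A flight of length $t$ is typically followed by one of length about $\sqrt t$; see [SV, De]. We need a quantitative form of this fact that can be iterated.

For $j\in\mathbb Z$, write $\tau_j=\tau\circ T^j$, let $p_j$ be the velocity on flight $j$, and put $f_j=\min(\tau_j,t)$.

### 4.1 Fronts

The collisions on one scatterer with a prescribed incoming velocity form a curve in $X$. A *front* is a smooth arc of such a curve or of one of its forward images. Fronts are unstable curves with uniformly bounded length and curvature [CM, Chapter 4].

On a front, let $d\xi=\cos\phi\,|dr|$ be the width element of the pencil of rays, and let $\vartheta$ be the outgoing direction. Let $K$ be the curvature of the scatterer. The mirror equation [CM, Chapter 3] gives
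$$|d\vartheta|=(2K+O(\cos\phi))\,|dr|,\qquad T^*d\xi=(\tau+O(1))\,|d\vartheta|,\tag{4.1}$$
where both error terms are nonnegative. In particular, $|d\vartheta|$ is comparable to arclength. Below, $|\cdot|$ and unmarked integrals over a front refer to arclength.

**Lemma 8.** *For every front $W$, every $j\ge0$ and every $s>0$,*
$$|W\cap\{\tau_j\ge s\}|\le C/s,\qquad\int_Wf_j\le C\log t.$$

*Proof.* The second bound follows by integrating the first. For $j=0$, the first bound follows from (H), since $\vartheta$ must lie within $O(1/s)$ of one of finitely many directions.

For general $j$, cut $T^jW$ along singularities and along the standard homogeneity strips, on which $\cos\phi\asymp k^{-2}$. Let $W_l$ be the pieces, and let $\mathcal J_l$ be the supremum of the Jacobian of $T^{-j}$ along $W_l$. By the case $j=0$, it suffices to prove
$$\sum_l\mathcal J_l\le C\quad\text{uniformly in $W$ and $j\ge1$}.\tag{4.2}$$

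Suppose first that $W$ lies in a single homogeneity strip. The growth lemma [CM, Theorem 5.52] implies that the points of $W$ whose images lie within $\varepsilon$ of an endpoint of their piece have total length $O(\varepsilon)$, uniformly in $j$. Letting $\varepsilon\to0$ and using bounded distortion gives (4.2). See also [DZ, §3] for this form of the lemma, for both finite and infinite horizon.

For a general front, it now suffices to check (4.2) for $j=1$, since the resulting pieces are homogeneous. By [CM, §4.10], the singularities cut $W$ into arcs indexed by integers $n\ge1$, with boundedly many arcs for each $n$. On such an arc $\tau\asymp n$, and on its image $\cos\phi=O(n^{-1/2})$. By (4.1), the inverse Jacobian on the image is $O(n^{-1}\cos\phi)$. The sum in (4.2) is therefore at most
$$C\sum_{n\ge1}n^{-1}\sum_{k\ge cn^{1/4}}k^{-2}<\infty.\qquad∎$$

### 4.2 Beams

Fix a corridor and drop the subscript $H$. A flight that crosses the corridor at a small angle $\alpha>0$ to $e$ ends on a scatterer touching its side, and has length
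$$\tau=\Delta/\alpha+O(1).\tag{4.3}$$
Indeed, after leaving the strip the ray cannot pass the next contact, and the scatterers that do not touch the strip lie at a positive distance from it. By (H), almost every sufficiently long flight is of this kind, for some corridor.

A *beam* $B\subset X$ of angle $\alpha$ and type $i$ is an interval of crossing flights with the following properties:

- their angles are $\alpha+O(\alpha^2)$;
- they all end on one scatterer, whose contact is of type $i$;
- their endpoints form a front $W=TB$.

The beam is *full* if one extreme ray is tangent to that scatterer and the other is tangent to the scatterer at the preceding contact. For a function $f$ on $X$, put
$$\langle f\rangle_B=\int_{TB}f\circ T^{-1}\,d\xi .$$

Let $B(i,\alpha)$ be the full beam of parallel rays of angle $\alpha$. Since $d\nu=d\alpha\,d\xi$, every $f$ supported on sufficiently long flights satisfies
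$$\int f\,d\nu=\sum_H\ \sum_{i\in I_0\cup I_1}\int\langle f\rangle_{B(i,\alpha)}\,d\alpha.\tag{4.4}$$

**Reflection of a beam.** Put the contact at the origin, with the corridor in $z>0$. Near the origin, the scatterer is bounded by $z=-K_ix^2/2+O(|x|^3)$. Parametrise $W$ by the signed outgoing angle $\alpha'$, counted positive into the corridor.

The ray tangent to this scatterer has $\alpha'=-\alpha+O(\alpha^2)$. The ray tangent to the preceding scatterer is $z=-\alpha(x+L_i)+O(\alpha^2)$. It hits our scatterer at $x=-\sqrt{2L_i\alpha/K_i}+O(\alpha)$ and leaves at the angle
$$\alpha'=a+O(\alpha),\qquad a:=\sqrt{8K_iL_i\alpha}.$$
For a full beam, $\alpha'$ runs between these two values. For any beam it stays in this range.

On $W$ we have $\cos\phi=\alpha'/2+O(\alpha)$ and $K=K_i+O(\sqrt\alpha)$. So (4.1) gives $d\xi=(\alpha'+O(\alpha))\,d\alpha'/(4K_i)$. With $W^+=W\cap\{\alpha'\ge2\alpha\}$, we obtain
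$$\langle f\circ T\rangle_B=\frac1{4K_i}\int_{W^+}f\,\alpha'\,d\alpha'+O\Big(\alpha\int_W|f|\Big).\tag{4.5}$$

**Children of a beam.** A ray of $W^+$ starts within $O(\alpha')$ of the contact and within $O(\alpha'^2)$ of the strip. It therefore enters the strip before meeting another scatterer, and crosses it.

The rays of a front diverge. As $\alpha'$ decreases, they hit the successive contact scatterers on the opposite side, passing from one to the next at a tangency. This divides $W^+$ into beams $B'$, which we call the *children* of $B$. All but the first and last are full.

By (4.3), the child ending at a contact at longitudinal distance $x$ has angle $\alpha_{B'}=\Delta/x$. When $B$ is full, $x$ runs through all contacts on the opposite side from $\Delta/a+O(1)$ to $\Delta/(2\alpha)+O(1)$. For any beam it runs through a subset of these. Hence
$$\sum_{B'}\alpha_{B'}^{2+\gamma}\le C\alpha^{(1+\gamma)/2}\qquad(0\le\gamma\le1).\tag{4.6}$$
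Finally, the second formula in (4.1) gives
$$\int_{B'}f\,\alpha'\,d\alpha'=\frac{\alpha_{B'}^2}{\Delta}\Big(\langle f\rangle_{B'}+O(\alpha_{B'})\,\langle|f|\rangle_{B'}\Big).\tag{4.7}$$

Define $\kappa_{0,i}=\Delta L_i$ and, for $i\in I_\varsigma$ and $k\ge1$,
$$\kappa_{k,i}=\frac{L_i(8K_iL_i)^{-\delta_k}}{(1-\delta_k)P}\sum_{i'\in I_{\varsigma+1}}\kappa_{k-1,i'}.\tag{4.8}$$

**Lemma 9.** *Fix $k\ge1$. For every beam $B$ of sufficiently small angle $\alpha$, and every $s>0$:*

*(a) $\langle1_{\{\tau_j\ge s\}}\rangle_B\le C_k\,\alpha^{1-\delta_k}/s$, uniformly in $j\ge k$.*

*(b) $\langle1_{\{\tau_k\ge s\}}\rangle_B\le C_k(\alpha/s+s^{-2})$.*

*(c) If $B$ is full and of type $i$, then*
$$\langle f_kp_k\rangle_B=\kappa_{k,i}\,\alpha^{1-\delta_k}e+O_k\big((\alpha+t^{-1})\log t\big).$$
*The same formula holds with $p_k$ and $e$ deleted.*

*Proof.* We use induction on $k$.

Let $k=1$. Part (a) follows from Lemma 8, since $\cos\phi=O(\sqrt\alpha)$ on $W$. On $W^+$, the condition $\tau\ge s$ forces $\alpha'\le C/s$. So (4.5) and Lemma 8 give (b). For (c), on $W^+$ we have $f_0p_0=\min(\Delta/\alpha',t)\,e+O(1)$. Therefore
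$$\int_{W^+}f_0p_0\,\alpha'\,d\alpha'=\Delta a\,e+O(\alpha+t^{-1}).$$
Since $\Delta a/(4K_i)=\kappa_{1,i}\sqrt\alpha$, part (c) follows from (4.5) and Lemma 8.

Let $k\ge2$. By (4.5), (4.7) and Lemma 8,
$$\langle1_{\{\tau_j\ge s\}}\rangle_B\le\frac{C\alpha}s+C\sum_{B'}\alpha_{B'}^2\,\langle1_{\{\tau_{j-1}\ge s\}}\rangle_{B'}.$$
The children have angles $O(\sqrt\alpha)$, so the induction hypothesis applies to them. Together with (4.6), it gives (a) and (b).

For (c), take $f=f_{k-1}p_{k-1}$ in (4.5) and (4.7). By Lemma 8, both $\int_W|f|$ and $\langle|f|\rangle_{B'}$ are $O(\log t)$. The error in (4.5) and the two extreme children thus contribute $O(\alpha\log t)$. Apply the induction hypothesis to the other children. By (4.6), the resulting errors add up to at most
$$C\sum_{B'}\alpha_{B'}^2(\alpha_{B'}+t^{-1})\log t\le C(\alpha+t^{-1})\log t.$$

Put $\gamma=1-\delta_{k-1}$. The contacts of a given type $i'$ form an arithmetic progression with step $P$. Comparing the sum with an integral gives
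$$\sum_{B'\text{ full, of type }i'}\frac{\alpha_{B'}^{2+\gamma}}\Delta=\frac1{P\Delta}\int_{\Delta/a}^\infty\Big(\frac\Delta x\Big)^{2+\gamma}dx+O(\alpha)=\frac{a^{1+\gamma}}{(1+\gamma)P}+O(\alpha).$$
Multiply by $\kappa_{k-1,i'}/(4K_i)$ and sum over $i'$. Since $1+\gamma=2(1-\delta_k)$, the main term is $\kappa_{k,i}\alpha^{1-\delta_k}$, by (4.8). The scalar version has the same proof. ∎

**Proposition 10.** *For each $k\ge1$,*
$$\int_{\{\tau\ge t\}}f_k\;p_0\otimes p_k\,d\nu=\pi|Q|\,\mathbf C_k\,t^{-2+\delta_k}+O_k(t^{-2}\log t),\tag{4.9}$$
$$\int_{\{\tau\ge t\}}f_k\,d\nu\le C_k\,t^{-2+\delta_k},\qquad\sup_{j\ge k}\int_{\{\tau\ge t\}}f_j\,d\nu\le C_k\,t^{-2+\delta_k}\log t.\tag{4.10}$$
*Moreover, for large $n$, all $j\ne0$ and $0<s\le2n$,*
$$\nu(n\le\tau<n+1,\ \tau_j\ge s)\le C_\epsilon\,n^{-2+\epsilon}s^{-2}.\tag{4.11}$$

*Proof.* Use (4.4). By (4.3), the conditions $\tau\ge t$ and $\alpha\le\Delta/t$ differ only for $\alpha$ in an interval of length $O(t^{-2})$. Also $p_0=e+O(1/t)$, and $\langle f_k\rangle_B=O(\log t)$. So in (4.9) we may integrate over $0<\alpha\le\Delta/t$ and replace $p_0$ by $e$, at a cost of $O(t^{-2}\log t)$.

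Iterating (4.8) gives
$$\sum_{i\in I_0\cup I_1}\kappa_{k,i}=\Delta P\sum_\varsigma\prod_{l=1}^kG_{\varsigma+l}(\delta_l).$$
Integrating Lemma 9(c) now proves (4.9) and the first bound in (4.10). The second bound follows by integrating Lemma 9(a) in $s$ and $\alpha$.

For (4.11), time reversal allows us to assume $j>0$. The relevant angles lie in an interval of length $O(n^{-2})$ around $\Delta/n$. Choose $k$ with $\delta_k\le\epsilon$. Use Lemma 9(b) for $j<k$ and Lemma 9(a) for $j\ge k$. This gives the bound $Cn^{-2}(s^{-2}+n^{-1+\epsilon}s^{-1})$, which implies (4.11) because $s\le2n$. ∎

## 5. Proofs of Theorems 1 and 2

By Proposition 7, it remains to evaluate the contributions of $\{n_t=0\}$ and $\{1\le n_t\le N\}$.

### 5.1 No collisions

Near a corridor, $d\mu=dx\,dz\,d\vartheta/(2\pi|Q|)$. Replace $\vartheta$ by the final transverse position $z'=z+t\sin\vartheta$. By (H), the set of pairs $(z,z')$ describing free segments contains $(0,\Delta_H)^2$ and lies in its $O(1/t)$-neighbourhood.

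On this set, $d\vartheta=t^{-1}(1+O(t^{-2}))\,dz'$. The velocity is $e_H+O(1/t)$, and the final longitudinal position is $x+t+O(1/t)$. Therefore
$$\int_{M_t}v\;w\circ\Phi^t\,d\mu=\frac1{2\pi|Q|\,t}\sum_H\int_0^{P_H}v_H(x)\,w_H(x+t)\,dx+O(t^{-1-\eta}).\tag{5.1}$$
In particular,
$$\int_{M_t}p\otimes(p\circ\Phi^t)\,d\mu=\mathbf C_0\,t^{-1}+O(t^{-2}).\tag{5.2}$$

### 5.2 Between $1$ and $N$ collisions

Given a trajectory segment of duration $t$, mark the longest of the complete flights that it meets. In case of a tie, mark the earliest.

For $y\in X$, let $\mathcal U(y)$ be the set of $u\in\mathbb R$ such that the segment $\Phi^{[u,u+t]}y$ contains between $1$ and $N$ collisions and its marked flight is the one starting at $y$. Splitting according to the index of the marked flight and using the invariance of $\nu$, we get, for bounded $\Psi$,
$$\int_{\{1\le n_t\le N\}}\Psi\,d\mu=\frac1{2\pi|Q|}\int_X\int_{\mathcal U(y)}\Psi(\Phi^uy)\,du\,d\nu(y).\tag{5.3}$$

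Put $S(y)=\max_{0<|j|\le N}\tau_j(y)$. If $u\in\mathcal U(y)$, then $[u,u+t]$ contains $0$ or $\tau(y)$, and it meets at most $N+1$ flights. Hence
$$|\mathcal U(y)|\le2N\min(S,t),$$
and $\mathcal U(y)$ is empty unless $\tau\ge t/(N+1)$ and $\tau\ge t-NS$. Among the points with $\tau\ge t/(N+1)$ we distinguish three cases.

*Case 1: $S\ge t/N$.* By (4.11), this set has $\nu$-measure $O(t^{-3+\epsilon})$. It contributes $O(t^{-2+\epsilon})$ to (5.3).

*Case 2: $S<t/N$ and $\tau<t$.* Consider a dyadic range $s\le S<2s$. If $\mathcal U(y)$ is nonempty, then $\tau$ is confined to an interval of length $2Ns$. By (4.11), such points have measure $O(t^{-2+\epsilon}s^{-1})$. Since $|\mathcal U(y)|\le4Ns$, the range contributes $O(t^{-2+\epsilon})$. There are $O(\log t)$ ranges, so their total contribution is also $O(t^{-2+\epsilon})$.

*Case 3: $S<t/N$ and $\tau\ge t$.* Here, up to endpoints,
$$\mathcal U(y)=\Big(-\sum_{j=1}^N\tau_{-j},\ 0\Big)\ \cup\ \Big(\tau-t,\ \tau-t+\sum_{j=1}^N\tau_j\Big).$$
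In the first interval, the segment begins in some flight $-j$ and ends in flight $0$. In the second, it begins in flight $0$ and ends in some flight $j$. The corresponding sets of $u$ have lengths $\tau_{-j}=f_{-j}$ and $\tau_j=f_j$.

By the estimate in Case 1, we may extend the resulting integrals of $f_{\pm j}$ to all of $\{\tau\ge t\}$, at a cost of $O(t^{-2+\epsilon})$.

Take $\Psi=1$. Time reversal exchanges $j$ and $-j$, so
$$\mu(1\le n_t\le N)=\frac1{\pi|Q|}\sum_{j=1}^N\int_{\{\tau\ge t\}}f_j\,d\nu+O(t^{-2+\epsilon})=O(t^{-3/2}).\tag{5.4}$$
The last step uses the first bound of (4.10) for $j=1$, and the second bound with $k=2$ for $j\ge2$.

Now take $\Psi=p\otimes(p\circ\Phi^t)$. Time reversal turns $f_{-j}\,p_{-j}\otimes p_0$ into $f_j\,p_j\otimes p_0$, so
$$\int_{\{1\le n_t\le N\}}p\otimes(p\circ\Phi^t)\,d\mu=\frac1{2\pi|Q|}\sum_{j=1}^N\int_{\{\tau\ge t\}}f_j\,(p_0\otimes p_j+p_j\otimes p_0)\,d\nu+O(t^{-2+\epsilon}).\tag{5.5}$$

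### 5.3 Conclusion

*Proof of Theorem 2.* The components of $p$ are Lipschitz and have mean zero, so Proposition 7 applies. By (5.2), the collision-free trajectories contribute $\mathbf C_0t^{-1}+O(t^{-2})$.

By (4.9), the term $j\le n$ in (5.5) equals $\mathbf C_jt^{-2+\delta_j}+O(t^{-2}\log t)$. By (4.10), the terms $j>n$ add up to $O(t^{-2+\delta_{n+1}}\log^4t)$. Taking $\epsilon<\delta_n$ completes the proof. ∎

*Proof of Theorem 1.* Proposition 7 and (5.4) give (1.1). Adding (5.1) gives (1.2).

For optimality, fix a corridor $H$ and take $v=w=p\cdot e_H$. By Theorem 2 and (5.2),
$$\int_{M\setminus M_t}v\;v\circ\Phi^t\,d\mu\sim(e_H\cdot\mathbf C_1e_H)\,t^{-3/2},$$
and $e_H\cdot\mathbf C_1e_H\ge c_{1,H}>0$. ∎

## References

[AD] J. Aaronson, M. Denker, Local limit theorems for partial sums of stationary sequences generated by Gibbs–Markov maps, *Stoch. Dyn.* 1 (2001).

[BBM] P. Bálint, O. Butterley, I. Melbourne, Polynomial decay of correlations for flows, including Lorentz gas examples, *Comm. Math. Phys.* 368 (2019); arXiv:1710.02671.

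[BDL] V. Baladi, M. Demers, C. Liverani, Exponential decay of correlations for finite horizon Sinai billiard flows, *Invent. Math.* 211 (2018).

[BK] P. Bálint, Á. Komálovics, Improved estimates of statistical properties in some non-uniformly hyperbolic dynamical systems, arXiv:2501.16102.

[Bl] P. Bleher, Statistical properties of two-dimensional periodic Lorentz gas with infinite horizon, *J. Stat. Phys.* 66 (1992).

[BMT] H. Bruin, I. Melbourne, D. Terhesiu, Sharp polynomial bounds on decay of correlations for multidimensional nonuniformly hyperbolic systems and billiards, arXiv:1811.07775.

[Ch1] N. Chernov, Decay of correlations and dispersing billiards, *J. Stat. Phys.* 94 (1999).

[Ch2] N. Chernov, A stretched exponential bound on time correlations for billiard flows, *J. Stat. Phys.* 127 (2007).

[CD] N. Chernov, D. Dolgopyat, Anomalous current in periodic Lorentz gases with infinite horizon, *Russian Math. Surveys* 64 (2009).

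[CM] N. Chernov, R. Markarian, *Chaotic Billiards*, Math. Surveys Monogr. 127, AMS, 2006.

[De] C. Dettmann, New horizons in multidimensional diffusion: the Lorentz gas and the Riemann Hypothesis, *J. Stat. Phys.* 146 (2012); arXiv:1103.1225.

[Do] D. Dolgopyat, On decay of correlations in Anosov flows, *Ann. of Math.* 147 (1998).

[DZ] M. Demers, H.-K. Zhang, Spectral analysis of the transfer operator for the Lorentz gas, *J. Mod. Dyn.* 5 (2011).

[FM] B. Friedman, R. Martin, Behavior of the velocity autocorrelation function for the periodic Lorentz gas, *Physica D* 30 (1988).

[Go] S. Gouëzel, Sharp polynomial estimates for the decay of correlations, *Israel J. Math.* 139 (2004).

[MT] I. Melbourne, D. Terhesiu, Operator renewal theory for continuous time dynamical systems with finite and infinite measure, *Monatsh. Math.* 182 (2017).

[Po] M. Pollicott, On the rate of mixing of Axiom A flows, *Invent. Math.* 81 (1985).

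[Sa] O. Sarig, Subexponential decay of correlations, *Invent. Math.* 150 (2002).

[SV] D. Szász, T. Varjú, Limit laws and recurrence for the planar Lorentz process with infinite horizon, *J. Stat. Phys.* 129 (2007).

[Yo] L.-S. Young, Statistical properties of dynamical systems with some hyperbolicity, *Ann. of Math.* 147 (1998).
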